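\documentclass[a4paper,oneside,11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\TT{\mathbb{T}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\un{\mathbf{1}}
\newcommand\SH{\mathbf{SH}}
\newcommand\DM{\operatorname{DM}}
\newcommand\cD{\mathcal{D}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cR{\mathcal{R}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Id{\operatorname{Id}}
\newcommand\cores{\operatorname{cores}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\kb{\bar{k}}
\newcommand\Qb{\overline{\QQ}}

\theoremstyle{plain}
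\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Exe}[Def]{Example}
\newtheorem{Par}[Def]{}

\title{Reconstructing a field from its motivic stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an uncountable field of characteristic zero is determined, among fields of characteristic zero, by its motivic stable homotopy category. The equivalences we allow need not respect the tensor product, the triangulation or the homotopy t-structure. The same holds for Voevodsky's motives with integral or rational coefficients. The proof combines the residue maps of cycle modules with a characterisation of Artin-Tate motives by a projectivity property. As an application, the stable homotopy category of the function field is a complete birational invariant of geometrically integral varieties over $\RR$ or $\QQ_p$.
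\end{abstract}

{\small\textbf{\textit{MSC---}} 14F42, 14C15, 19D45, 12F20}

\tableofcontents

\section{Introduction}

A scheme can often be recovered from a category attached to it. Bondal and Orlov \cite{BO01} showed that a smooth projective variety with ample or anti-ample canonical bundle is determined by its derived category, and Balmer \cite{Bal05} recovered any noetherian scheme from its tensor category of perfect complexes. For the spectrum of a field these statements are immediate, because the field is the endomorphism ring of the unit. The situation is different for the Morel-Voevodsky stable homotopy category $\SH(k)$. By a theorem of Morel \cite{Mor04}, the endomorphism ring of its unit is the Grothendieck-Witt ring of $k$, and the category is not $k$-linear. This leads to the reconstruction problem: \emph{does $\SH(k)$ determine $k$?}

Several parts of $\SH(k)$ retain little information on the field. R\"ondigs and {\O}stv{\ae}r \cite{RO08} proved that motivic homotopy theory with finite coefficients is rigid under extensions of algebraically closed fields. Bachmann \cite{Bac18} proved that the $\rho$-inverted category depends only on the space of orderings. The absolute Galois group is not enough either. It is the same for all real closed fields, and there are non-isomorphic $p$-adic fields with isomorphic Galois groups \cite{JR79}.

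The closest positive results concern Milnor K-theory. Bogomolov and Tschinkel \cite{BT09}, and then Cadoret and Pirutka \cite{CP21}, recovered function fields of dimension at least two from their Milnor K-rings. Topaz \cite{Top22} showed that the rational Milnor K-ring determines any perfect field of absolute transcendence degree at least five. This ring can be read off from $\SH(k)$ once the tensor product and the object $\Gm$ are given. However, it is not clear that an equivalence preserves $\Gm$, even if it is monoidal, since there are many other invertible objects \cite{Bac17}. A general equivalence need not even preserve the unit.

\subsection{Current work}

We solve the reconstruction problem for uncountable fields of characteristic zero, with no extra structure on the category.

\begin{Main}[Theorem \ref{ThmSH}]
Let $k$ and $k'$ be fields of characteristic zero, with $k$ uncountable. If the categories $\SH(k)$ and $\SH(k')$ are equivalent, then the fields $k$ and $k'$ are isomorphic. The same holds for $\DM(-,\ZZ)$, for $\DM(-,\QQ)$, and for the subcategories of compact objects of these three categories.
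\end{Main}

This applies to $\RR$, to $p$-adic fields, to fields of Laurent series in characteristic zero, and to all their extensions. We deduce it from a more precise statement about the category $\cD(k)$ of geometric motives with rational coefficients. Put $\TT=\un(1)[1]$, so that a unit $y$ of $k$ defines a morphism $[y]:\un\to\TT$.

\begin{Main}[Theorem \ref{ThmMain}]
Let $k$ and $k'$ be uncountable fields of characteristic zero, and let $\Phi:\cD(k)\to\cD(k')$ be an equivalence of categories. There is a unique field isomorphism $\sigma_\Phi:k\to k'$ such that, under a suitable isomorphism $\Phi(\TT)\simeq\Phi(\un)\otimes\TT$,
\begin{center}
$\Phi([y])=\Id_{\Phi(\un)}\otimes[\sigma_\Phi(y)]$ \quad for all $y\in k^\times$.
\end{center}
The assignment $\Phi\mapsto\sigma_\Phi$ is compatible with composition.
\end{Main}

The proof studies the autoequivalence $\Theta$ of $\cD(k)$ obtained by transporting the functor $-\otimes\TT$ of $\cD(k')$. The morphisms between two motives over varying fields form a cycle module. Taking a residue shows that a morphism $N\to M\otimes\TT$ splits as soon as $\Id_M\otimes[t]$ factors through it for uncountably many units $t$ (Lemma \ref{LemSplit}). This property is preserved by any equivalence, and it forces $\Theta(\un)$ to be projective with respect to the homotopy t-structure over $k$. We then prove that such projective objects are Artin-Tate (Theorem \ref{ThmProj}).

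That step uses the generic point argument of Bloch and Srinivas \cite{BS83}. Totaro \cite{Tot16} used the same argument to characterise mixed Tate motives by a K\"unneth property. The view of generic motives as projective objects goes back to Bondarko's Gersten weight structure \cite{Bon10}.

It remains to recover the addition of the field. We obtain it from the classical five-term configuration $x$, $y$, $xy$, $(1-x)/(1-xy)$ by taking logarithmic derivatives (Proposition \ref{ProSteinberg}). This is an elementary relative of the results of \cite{BT09,BRT19,Top22}, on which our proof does not depend.

Here is a geometric consequence.

\begin{Main}[Theorem \ref{ThmBir}]
Let $K$ be $\RR$ or $\QQ_p$. Two geometrically integral $K$-varieties $X$ and $Y$ are birational over $K$ if and only if the categories $\SH(K(X))$ and $\SH(K(Y))$ are equivalent.
\end{Main}

Our method does not cover countable fields or fields of positive characteristic. Uncountability is used in a pigeonhole argument (Proposition \ref{ProAT}), and characteristic zero is needed for the logarithmic derivatives.

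\subsection{Outline of the paper}

Section \ref{SecCycle} recalls the cycle module of a motive and studies multiplication by a generic unit. Section \ref{SecAT} contains the characterisation of Artin-Tate motives. Section \ref{SecSteinberg}, which is purely algebraic, builds a field embedding out of Steinberg relations.

These results are combined in Section \ref{SecMain} to construct $\sigma_\Phi$. In Section \ref{SecApp} we pass from rational motives to $\SH(k)$ and give the applications.

\subsection{Notation}

All fields have characteristic zero. The fields $k$, $k'$, $k''$ are uncountable, except where Section \ref{SecApp} says otherwise. We write $\kb$ for an algebraic closure of $k$ and $G_k$ for the absolute Galois group.

A property holds for \emph{almost all} elements of a set if it holds outside a countable subset. A subfield of $k$ is \emph{small} if it is countable and algebraically closed in $k$. Every countable subset of $k$ lies in a small subfield.

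For an abelian group $A$ we put $A_\QQ=A\otimes\QQ$. For a field $E$, the group $E^\times_\QQ$ is written additively and $[t]$ is the class of $t\in E^\times$. We put $\Omega_E=\Omega^1_{E/\QQ}$. If $F\subset E$, the map $E\otimes_F\Omega_F\to\Omega_E$ is injective, and $du$ lies in its image if and only if $u$ is algebraic over $F$.

An equivalence between additive categories is automatically additive. We use this without further mention.

\section{Motives and cycle modules}\label{SecCycle}

\subsection{Recollection and notations}

For a field $F$, let $\cD(F)=\DM_{gm}(F,\QQ)$ be Voevodsky's category of geometric motives with rational coefficients \cite{Voe00,MVW06}. It is the category of compact objects of $\DM(F,\QQ)$. It is an idempotent complete rigid tensor triangulated category, generated as a thick subcategory by the motives $M(X)(n)$ with $X$ smooth projective and $n\in\ZZ$. We write $\Hom_F$ for its groups of morphisms, $N^\vee$ for the dual of $N$, and $N_E$ for the base change of $N$ to an extension $E$.

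We put $\TT=\un(1)[1]$ and $N\{n\}=N\otimes\TT^{\otimes n}$. A \emph{Tate object} is an object of the form $\un\{n\}[j]$ with $n,j\in\ZZ$.

\begin{Par}{\sc Duality and Gysin triangles.}\label{ParDual}
If $X$ is smooth projective of pure dimension $d$, then $M(X)^\vee(d)[2d]\simeq M(X)$. In particular, for a finite extension $L/F$, the motive $M(L)=M(\Spec L)$ is self-dual. We also have $\Hom_F(M(L),N)=\Hom_L(\un,N_L)$.

If $Z$ is a smooth closed subscheme of pure codimension $c$ in a smooth scheme $X$, the cone of $M(X-Z)\to M(X)$ is $M(Z)(c)[2c]=M(Z)\{c\}[c]$. See \cite{Voe00}.
\end{Par}

\begin{Par}{\sc Motivic cohomology.}\label{ParCoh}
For $X$ smooth, the group $\Hom_F(M(X),\un(n)[j])$ is the higher Chow group $\operatorname{CH}^n(X,2n-j)_\QQ$, and it vanishes for $n<0$. The graded ring $\bigoplus_n\Hom_F(\un,\un\{n\})$ is the Milnor ring $K^M_*(F)_\QQ$. See \cite{MVW06}.

Two consequences follow by duality and a thick subcategory argument.
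\begin{enumerate}
\item If $F$ is countable, all the groups $\Hom_F(M,N)$ are countable.
\item For $N\in\cD(F)$ there is an integer $n_0$ such that $\Hom_E(\un,N_E\{n\}[j])=0$ for all $n<n_0$, all $j$ and all extensions $E/F$.
\end{enumerate}
\end{Par}

\begin{Par}{\sc Continuity.}\label{ParCont}
If $E$ is a filtered union of subfields $E_i$, then $\cD(E)$ is the $2$-colimit of the categories $\cD(E_i)$. Thus any finite diagram in $\cD(k)$ is defined over a small subfield. Moreover, for $N\in\cD(F)$ and any extension $E/F$,
\begin{center}
$\Hom_E(\un,N_E)=\operatorname{colim}_R\Hom_F(M(\Spec R),N)$,
\end{center}
where $R$ runs through the smooth $F$-subalgebras of $E$ of finite type. See \cite[\S\S4.3, 14.3, 16.1]{CD19}.
\end{Par}

For $N\in\cD(F)$ and an extension $E/F$, we put
\begin{center}
$\hat N_n(E)=\Hom_E(\un,N_E\{n\})$.
\end{center}
These groups are the fibres of the zeroth homotopy module of $N$. The description of homotopy modules by their fibres is due to D\'eglise \cite{Deg11} for motives, and to Feld \cite{Fel21} for arbitrary motivic spectra. Together with the basic properties of the homotopy t-structure, it gives the following.

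\begin{The}[\cite{Deg11,Fel21}]\label{ThmCycle}
Restricted to finitely generated extensions of $F$, the groups $\hat N_n(E)$ form a cycle module in the sense of Rost \cite{Ros96}, functorially in $N$. Moreover:
\begin{enumerate}
\item if $\widehat{N[j]}=0$ for all $j\in\ZZ$, then $N=0$;
\item if $X$ is smooth and $j>0$, then $\widehat{M(X)[j]}=0$.
\end{enumerate}
\end{The}

\begin{Par}{\sc Rules.}\label{ParRules}
Cycle modules over $F$ form an abelian category, with kernels and cokernels computed field by field. A cycle module $H$ carries restriction maps, corestriction maps, an action of Milnor K-theory, and residue maps $\partial_v$ for the divisorial valuations $v$ over $F$. We need three rules from \cite[\S1]{Ros96}.
\begin{description}
\item[(C1)] For a finite extension, restriction followed by corestriction is multiplication by the degree.
\item[(C2)] Let $v$ be a valuation of $E$ which is trivial on a subextension $E_0$. For $x\in H(E_0)$ and $t\in E^\times$, we have $\partial_v([t]\cdot x_E)=v(t)\,x_{\kappa(v)}$.
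\item[(C3)] For $E'/E$ finite and $v$ a valuation of $E$, we have $\partial_v\circ\cores=\sum_{w|v}\cores\circ\,\partial_w$.
\end{description}
\end{Par}

\begin{Lem}\label{LemInj}
The restriction maps of a cycle module of $\QQ$-vector spaces are injective. The base change functor $\cD(F)\to\cD(E)$ is faithful for every extension $E/F$.
\end{Lem}
\begin{proof}
For a finite extension, use (C1). For an extension $E_0\subset E_0(s)$, use (C2) with $t=s$ and the $s$-adic valuation. Every finitely generated extension is a tower of these. The second claim follows by applying the first to the cycle module of $M^\vee\otimes N$, and then using continuity.
\end{proof}

\subsection{Generic units}

For $a\in k^\times_\QQ=\Hom_k(\un,\TT)$ and $M\in\cD(k)$, put $a_M=\Id_M\otimes a:M\to M\{1\}$. This morphism is natural in $M$. For $f:M\to N$ we write
\begin{center}
$a\cdot f=a_N\circ f=f\{1\}\circ a_M$.
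\end{center}
Up to a sign which plays no role below, this is the action of $a$ on the cycle module of $M^\vee\otimes N$. Note that $[s]_{M\{1\}}\circ[t]_M=0$ whenever $\{t,s\}=0$ in $K_2^M(k)_\QQ$. This applies to $s=t$ and to $s=1-t$.

\begin{Lem}\label{LemIndep}
Let $k_0\subset k$ be small, let $f_1,\dots,f_r\in\Hom_{k_0}(M,N)$ and let $a_1,\dots,a_r\in k^\times_\QQ$. If $\sum_i a_i\cdot f_i=0$ in $\cD(k)$, then $\sum_i a_i\otimes f_i$ vanishes in $(k^\times/k_0^\times)_\QQ\otimes\Hom_{k_0}(M,N)$.

In particular, if $f$ is a non-zero morphism of $\cD(k)$, then $[t]\cdot f\neq0$ for almost all $t\in k^\times$.
\end{Lem}
\begin{proof}
After regrouping terms and clearing denominators, we may assume that the $f_i$ are linearly independent over $\QQ$ and that $a_i=[t_i]$. We must show that each $t_i$ lies in $k_0$.

By Lemma \ref{LemInj}, the relation holds over $E=k_0(t_1,\dots,t_r)$. If some $t_j$ is not in $k_0$, it is transcendental over $k_0$, so $E/k_0$ has a divisorial valuation $v$ with $v(t_j)\neq0$. Rule (C2) gives $\sum_i v(t_i)f_i=0$ over $\kappa(v)$, hence over $k_0$. This contradicts the independence of the $f_i$.

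The last claim follows because $k^\times/k_0^\times$ is torsion-free.
\end{proof}

\begin{Lem}[Generic splitting]\label{LemSplit}
Let $g:N\to M\{1\}$ be a morphism of $\cD(k)$. If $[t]_M$ factors through $g$ for uncountably many $t\in k^\times$, then $g$ is a split epimorphism.
\end{Lem}
\begin{proof}
Descend $g$ to a small subfield $k_0$. Let $Q$ be the cokernel of the morphism of cycle modules over $k_0$ induced by
\begin{center}
$\Id\otimes g:M^\vee\otimes N\to M^\vee\otimes M\{1\}$.
\end{center}
The identity of $M$ defines a class $e\in Q_{-1}(k_0)$. Choose $t\notin k_0$ such that $[t]_M$ factors through $g$. Then $[t]\cdot e$ vanishes over a finitely generated extension of $k_0(t)$, hence over $k_0(t)$ by Lemma \ref{LemInj}. Its residue at $t=0$ is $e$, so $e=0$. This means that $g\{-1\}$ has a section.
\end{proof}

\begin{Lem}\label{LemDetect}
Let $N\in\cD(k)$.
\begin{enumerate}
\item If $\hat N_n(E)\neq0$ for some extension $E/k$, then $\hat N_{n+1}(k)\neq0$.
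\item If $N\neq0$, there is a non-zero morphism from a Tate object to $N$.
\item Any two Tate objects are joined by a zigzag of non-zero morphisms between Tate objects.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Descend $N$ to a small subfield $k_0$. By continuity there are a finitely generated extension $E_1/k_0$ and a non-zero class $x\in\hat N_n(E_1)$. Write $E_1=F(\theta)$, with $F/k_0$ purely transcendental and $\theta$ algebraic over $F$. Consider
\begin{center}
$y=\cores_{E_1(s)/F(s)}([s-\theta]\cdot x)\in\hat N_{n+1}(F(s))$.
\end{center}
Let $v$ be the valuation of $F(s)$ defined by the minimal polynomial of $\theta$. The valuation of $E_1(s)$ at $s=\theta$ lies over $v$ and has the same residue field $E_1$. The function $s-\theta$ is a unit at the other valuations over $v$. By (C2) and (C3), we get $\partial_v(y)=x$, so $y\neq0$. Since $k$ is uncountable, $F(s)$ embeds into $k$ over $k_0$, and Lemma \ref{LemInj} applies.

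(2) Combine (1) with Theorem \ref{ThmCycle}(1).

(3) We have $\Hom_k(\un,\un\{1\})\neq0$. By Borel's theorem \cite{Bor74}, the group
\begin{center}
$\Hom_{\QQ(i)}(\un,\un\{2\}[-1])=K_3(\QQ(i))_\QQ$
\end{center}
is non-zero. Lemma \ref{LemInj} and (1), applied to $N=\un[-1]$ and $E=k(i)$, give $\Hom_k(\un,\un\{3\}[-1])\neq0$. The claim follows by tensoring these two kinds of morphisms with Tate objects.
\end{proof}

\begin{Lem}\label{LemRigid}
Let $F$ be an uncountable field and let $\alpha_1,\alpha_2:F\to k$ be field embeddings. Let $f_1,f_2:M\to N$ be morphisms of $\cD(k)$ with $f_1\neq0$. If $[\alpha_1(t)]\cdot f_1=[\alpha_2(t)]\cdot f_2$ for all $t\in F^\times$, then $\alpha_1=\alpha_2$.
\end{Lem}
\begin{proof}
Descend $f_1$ and $f_2$ to a small subfield $k_0$. For almost all $t$ we have $\alpha_1(t)\notin k_0$. By Lemma \ref{LemIndep}, there is therefore $c\in\QQ^\times$ such that $f_2=cf_1$ and $[\alpha_1(t)]=c[\alpha_2(t)]$ in $(k^\times/k_0^\times)_\QQ$ for all $t$.

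Take $t$ with $u=\alpha_1(t)\notin k_0$, and put $w=\alpha_2(t)$. Applying the relation to $t$ and to $1-t$, we obtain in $\Omega^1_{k/k_0}$
\begin{center}
$\dfrac{du}{u}=c\,\dfrac{dw}{w}$ \quad and \quad $\dfrac{du}{u-1}=c\,\dfrac{dw}{w-1}$.
\end{center}
As $du\neq0$, this gives $(u-1)/u=(w-1)/w$, that is, $u=w$. The two embeddings agree on almost all elements, hence everywhere.
\end{proof}

\section{From projective objects to Artin-Tate motives}\label{SecAT}

\subsection{Recollection on Artin-Tate motives}

We identify a finite-dimensional continuous $\QQ$-representation $V$ of $G_k$ with the corresponding Artin motive, a retract of a finite sum of motives $M(L)$. Let $\cA_n(k)$ be the full subcategory of objects isomorphic to some $V\{n\}$. Let $\cA(k)$ consist of the finite sums of such objects, with $n$ varying. By \ref{ParCoh} and Galois descent,
\begin{equation}\label{EqHom}
\Hom_k(V\{m\},V'\{n\})=\bigl(\Hom(V,V')\otimes K^M_{n-m}(\kb)_\QQ\bigr)^{G_k},
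\end{equation}
and composition is given by the product of Milnor K-theory. In the endomorphism ring of an object of $\cA(k)$, the morphisms which raise the twist form a nilpotent ideal. Hence $\cA(k)$ is closed under retracts. Its indecomposable objects are the $V\{n\}$ with $V$ irreducible.

\begin{Par}\label{ParRegular}
Let $L/k$ be a finite Galois extension with basis $b_1,\dots,b_r$. Choose $t_1,\dots,t_r\in k$ algebraically independent over the field generated by the conjugates of the $b_i$. The matrix formed by these conjugates is invertible, so the conjugates of $u=\sum_i t_ib_i$ are algebraically independent over $\QQ$. They span a regular representation $R_L\subset L^\times_\QQ$, and $\dlog$ induces an injection $\kb\otimes R_L\to\Omega_{\kb}$.
\end{Par}

\begin{Pro}\label{ProLevels}
Let $\Theta$ be an autoequivalence of $\cA(k)$. There is an integer $a$, called the \emph{degree} of $\Theta$, such that $\Theta(\cA_n(k))=\cA_{n+a}(k)$ for all $n$. Moreover, $\Theta(\un)\simeq\chi\{a\}$ for a representation $\chi$ of dimension one.
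\end{Pro}
\begin{proof}
Let $V\{m\}$ and $V'\{n\}$ be non-isomorphic indecomposable objects. There is a non-zero morphism from the first to the second if and only if $m<n$. Indeed, the condition is necessary by \eqref{EqHom}. It is sufficient for $n=m+1$ by \ref{ParRegular}, and then for all $n>m$ by Lemma \ref{LemIndep}. So $\Theta$ permutes the categories $\cA_n(k)$ through an increasing bijection of $\ZZ$, which is a translation.

For the second claim, consider the following property of an object $A\in\cA_n(k)$.
\begin{center}
$(*)$\quad For every non-zero $x:A\to B$ with $B\in\cA_{n+1}(k)$, there is\\
a non-zero $y:B\to C$ with $C\in\cA_{n+2}(k)$ and $y\circ x=0$.
\end{center}
It is preserved by $\Theta$.

The object $\un$ satisfies $(*)$. To see this, write $x=\sum_i e_i\otimes x_i$ with $B=V\{1\}$ and $(e_i)$ a basis of $V$. Let $m_i:V\to\Sym^2V$ be multiplication by $e_i$. Then $y=\sum_i m_i\otimes x_i$ is a non-zero morphism $V\{1\}\to(\Sym^2V)\{2\}$. We have $y\circ x=\pm\sum_{i,j}e_ie_j\otimes\{x_i,x_j\}=0$, because symbols are alternating in $K_2^M(\kb)_\QQ$.

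It remains to see that $V\{n\}$ fails $(*)$ when $V$ is irreducible of dimension at least two. Choose an embedding $x:V\to R_L$ for a suitable $L$, and view it as a morphism $V\{n\}\to\un\{n+1\}$. Suppose that $y\circ x=0$, and let $z\in\kb^\times_\QQ$ be a coordinate of $y$. Then $\{x(v),z\}=0$ for all $v\in V$, so $\dlog x(v)\wedge\dlog z=0$. The forms $\dlog x(v)$ span a space of dimension at least two. Hence $\dlog z=0$ and $z\in\Qb^\times_\QQ$. Now Lemma \ref{LemIndep}, applied to $\Qb\subset\kb$ and to the relation $x(v)\cdot z=0$, gives $z=0$. Thus $y=0$.
\end{proof}

\subsection{A characterisation by projectivity}

For $d\geq0$, let $\cG_d$ be the class of finite sums of motives $M(X)\{n\}$, where $n\in\ZZ$ and $X$ is smooth quasi-projective over $k$ of dimension at most $d$. Let $\cC_d$ be the smallest class which contains $\cG_d$ and is closed under isomorphisms, extensions and the shift $[1]$. We put $\cC_{-1}=0$ and $\cC=\bigcup_d\cC_d$. All these classes are stable under the twists $\{n\}$, and $\cA(k)$ consists of the retracts of objects of $\cG_0$.

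\begin{Lem}\label{LemC}
\begin{enumerate}
\item Let $N\in\cC$ and let $X$ be smooth. Every morphism $M(X)\{n\}\to N[1]$ vanishes on a dense open subscheme of $X$. In particular, $\Hom_k(A,N[1])=0$ for $A\in\cA(k)$.
\item Let $X$ be smooth quasi-projective of pure dimension $d$, let $U\subset X$ be a dense open subscheme, and let $C$ be the cone of $M(U)\to M(X)$. Then $C[-1]$ and $C^\vee(d)[2d]$ belong to $\cC_{d-1}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) By Theorem \ref{ThmCycle}(2), we have $\widehat{N[j]}=0$ for all $N\in\cC$ and $j>0$. Apply continuity at the generic points of $X$.

(2) Stratify $X-U$ by smooth connected subschemes $Z_i$, of dimensions $e_i<d$. By \ref{ParDual}, $C$ is an iterated extension of the motives $M(Z_i)\{d-e_i\}[d-e_i]$. This proves the first claim. It also shows that $C^\vee(d)[2d]$ is an iterated extension of the motives $M(Z_i)^\vee(e_i)[2e_i]$.

We prove the second claim by induction on $d$. Let $\bar Z_i$ be a smooth projective compactification of $Z_i$, and let $C_i$ be the cone of $M(Z_i)\to M(\bar Z_i)$. By duality, $M(Z_i)^\vee(e_i)[2e_i]$ is the cone of a morphism $C_i^\vee(e_i)[2e_i]\to M(\bar Z_i)$. The source lies in $\cC_{e_i-1}$ by induction, so the cone lies in $\cC_{e_i}\subset\cC_{d-1}$.
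\end{proof}

\begin{Def}
An object $W\in\cD(k)$ is \emph{projective} if it is a retract of an object of some $\cG_d$ and satisfies $\Hom_k(W,N[1])=0$ for all $N\in\cC$.
\end{Def}

\begin{Lem}\label{LemLift}
Let $W$ be projective.
\begin{enumerate}
\item Let $N'\to N\to N''\to N'[1]$ be a distinguished triangle with $N'\in\cC$. Let $w:W\to N$ be a morphism whose composite to $N''$ factors through $\cG_d$. Then $w$ is the sum of a morphism factoring through $\cG_d$ and a morphism factoring through $N'$.
\item Every morphism from $W$ to an object of $\cC_d$ factors through $\cG_d$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $W\to G\to N''$ be a factorisation with $G\in\cG_d$. By Lemma \ref{LemC}(1), shrinking the schemes which occur in $G$ gives a morphism $G'\to G$, with $G'\in\cG_d$, such that $G'\to N''$ lifts to $N$. The cone of $G'\to G$ lies in $\cC[1]$ by Lemma \ref{LemC}(2), so $W\to G$ lifts to $G'$. The composite $W\to G'\to N$ differs from $w$ by a morphism which factors through $N'$.

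(2) The objects of $\cC_d$ with this property include those of $\cG_d$. They include the shifts $N[1]$ with $N\in\cC_d$, which receive no non-zero morphism from $W$. They are closed under extensions by (1).
\end{proof}

\begin{The}\label{ThmProj}
An object of $\cD(k)$ is projective if and only if it belongs to $\cA(k)$.
\end{The}
\begin{proof}
The objects of $\cA(k)$ are projective by Lemma \ref{LemC}(1).

Conversely, let $W$ be projective and let $X$ be smooth, connected and quasi-projective of dimension $d\geq1$. We claim that every $w:W\to M(X)\{n\}$ factors through $\cG_{d-1}$. Since $\Id_W$ factors through some $\cG_d$, descending induction then shows that it factors through $\cG_0$, which proves the theorem.

Replacing $W$ by a twist, we may assume $n=0$. Let $\bar X$ be a smooth projective compactification of $X$. The fibre of $M(X)\to M(\bar X)$ lies in $\cC_{d-1}$ by Lemma \ref{LemC}(2). By Lemma \ref{LemLift}, it is therefore enough to treat the case where $X$ is projective.

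By duality, $w$ corresponds to a morphism
\begin{center}
$\tilde w:M(X)\to W^\vee(d)[2d]$.
\end{center}
Descend $X$, $W$ and $\tilde w$ to a small subfield $k_0$, and write $X_0$ for the model of $X$. The field $k_0(X_0)$ embeds over $k_0$ into a finite extension $L$ of $k$. The value of $\tilde w$ at the resulting $L$-point lies in
\begin{center}
$\Hom_L(\un,W_L^\vee(d)[2d])=\Hom_k(W,M(L)\{d\}[d])$.
\end{center}
This group is zero because $W$ is projective and $d\geq1$. By Lemma \ref{LemInj}, $\tilde w$ vanishes at the generic point of $X_0$. By continuity it vanishes on a dense open subscheme $U$ of $X$.

Thus $\tilde w$ factors through the cone $C$ of $M(U)\to M(X)$. Dually, $w$ factors through $C^\vee(d)[2d]$, which lies in $\cC_{d-1}$. The claim follows from Lemma \ref{LemLift}(2).
\end{proof}

\section{From Steinberg relations to field embeddings}\label{SecSteinberg}

In this section, $F$ is an uncountable field, $K$ is a field and $\Omega$ is a $K$-vector space.

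\subsection{Sparse homomorphisms}

\begin{Def}
A homomorphism $\delta:F^\times\to\Omega$ is \emph{sparse} if the inverse image of every $K$-subspace of dimension at most one is countable.
\end{Def}

\begin{Exe}\label{ExeSparse}
If $\varphi:F^\times\to K^\times_\QQ$ has countable kernel, then $\dlog\circ\,\varphi:F^\times\to\Omega_K$ is sparse. Indeed, a line of $\Omega_K$ lies in $K\otimes_{K_0}\Omega_{K_0}$ for some countable subfield $K_0$, and only countably many elements of $K$ are algebraic over $K_0$.
\end{Exe}

\begin{Lem}\label{LemProp}
Let $\delta,\delta':F^\times\to\Omega$ be homomorphisms, with $\delta$ sparse. If $\delta(t)\wedge\delta'(t)=0$ for almost all $t$, then $\delta'=c\,\delta$ for some $c\in K$.
\end{Lem}
\begin{proof}
On a set $S$ with countable complement, we have $\delta(t)\neq0$ and $\delta'(t)=c(t)\delta(t)$. Fix $s\in S$. For almost all $t$, the elements $t$ and $st$ lie in $S$ and the vectors $\delta(s),\delta(t)$ are independent. Additivity then gives $c(s)=c(st)=c(t)$. So $c$ is constant on $S$, and $S$ generates $F^\times$.
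\end{proof}

\subsection{The five-term computation}

\begin{Pro}\label{ProSteinberg}
Let $\delta:F^\times\to\Omega$ be a sparse homomorphism such that $\delta(t)\wedge\delta(1-t)=0$ for all $t\neq0,1$. There is a field embedding $\tau:F\to K$ such that, for almost all $t$,
\begin{equation}\label{EqTau}
\delta(1-t)=\frac{\tau(t)}{\tau(t)-1}\,\delta(t).
\end{equation}
\end{Pro}
\begin{proof}
Let $S$ be the set of $t\neq0,1$ such that $\delta(t)$, $\delta(1-t)$ and $\delta(t/(1-t))$ are non-zero. It has countable complement and is stable under $t\mapsto1-t$. For $t\in S$ we have $\delta(1-t)=r(t)\delta(t)$ with $r(t)\neq0,1$. Define $\tau(t)=r(t)/(r(t)-1)$. Then \eqref{EqTau} holds on $S$. Since $r(1-t)=1/r(t)$, we also have
\begin{equation}\label{EqOneMinus}
\tau(1-t)=1-\tau(t)\qquad(t\in S).
\end{equation}

\emph{Multiplicativity.} Fix $x\in S$. For almost all $y$, the elements $y$ and $xy$ lie in $S$ and the vectors $\delta(x),\delta(y)$ are independent. Put $\alpha=r(x)$, $\beta=r(y)$, $\gamma=r(xy)$ and $u=(1-x)/(1-xy)$. Then $1-u=x(1-y)/(1-xy)$, so
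\begin{align*}
\delta(u)&=(\alpha-\gamma)\,\delta(x)-\gamma\,\delta(y),\\
\delta(1-u)&=(1-\gamma)\,\delta(x)+(\beta-\gamma)\,\delta(y).
\end{align*}
The relation $\delta(u)\wedge\delta(1-u)=0$ reads $\alpha\beta=\gamma(\alpha+\beta-1)$. Equivalently,
\begin{center}
$(1-\alpha^{-1})(1-\beta^{-1})=1-\gamma^{-1}$,
\end{center}
that is, $\tau(xy)=\tau(x)\tau(y)$.

Every $a\in F^\times$ is a product $x_1x_2$ of two elements of $S$, and then $\tau(ay)=\tau(x_1)\tau(x_2)\tau(y)$ for almost all $y$. So the ratio $\tau(ay)/\tau(y)$ takes a single value for almost all $y$. This value is multiplicative in $a$ and equals $\tau(a)$ for $a\in S$. We have thus extended $\tau$ to a homomorphism $F^\times\to K^\times$. Put $\tau(0)=0$.

\emph{Additivity.} Let $a\in F^\times$. For almost all $y$ we have $a/y\in S$, and \eqref{EqOneMinus} gives $\tau(y-a)=\tau(y)-\tau(a)$. This also holds for $a=0$. Hence, for $a,b\in F$ and almost all $y$,
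\begin{center}
$\tau(y)-\tau(a+b)=\tau((y-a)-b)=\tau(y)-\tau(a)-\tau(b)$.
\end{center}
So $\tau$ is a ring homomorphism.
\end{proof}

\section{An isomorphism of fields}\label{SecMain}
\setcounter{Def}{0}

We now prove the main result on rational motives.

\begin{The}\label{ThmMain}
Let $\Phi:\cD(k)\to\cD(k')$ be an equivalence of categories. There is a unique field isomorphism $\sigma_\Phi:k\to k'$ for which there exists an isomorphism $\iota:\Phi(\TT)\to\Phi(\un)\{1\}$ with
\begin{center}
$\iota\circ\Phi([y])=[\sigma_\Phi(y)]_{\Phi(\un)}$ \quad for all $y\in k^\times$.
\end{center}
If $\Psi:\cD(k')\to\cD(k'')$ is another equivalence, then $\sigma_{\Psi\Phi}=\sigma_\Psi\sigma_\Phi$. If $\Phi$ is the base change along an isomorphism $\sigma$, then $\sigma_\Phi=\sigma$.
\end{The}

\subsection{The transported twist}

\begin{Par}\label{ParTheta}
Fix a quasi-inverse $\Phi^{-1}$. Define an autoequivalence $\Theta=\Theta_\Phi$ of $\cD(k)$ by
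\begin{center}
$\Theta(M)=\Phi^{-1}(\Phi(M)\{1\})$.
\end{center}
For $t\in k'^\times$, let $x_t^M:M\to\Theta(M)$ be the morphism corresponding to $[t]_{\Phi(M)}$. Lemmas \ref{LemIndep} and \ref{LemSplit} over $k'$, and the relations in $K_2^M(k')_\QQ$, give three properties.
\begin{description}
\item[(T1)] If $M\neq0$, then $t\mapsto x_t^M$ is a homomorphism with countable kernel.
\item[(T2)] If $x_t^M$ factors through $g:N\to\Theta(M)$ for uncountably many $t$, then $g$ is a split epimorphism.
\item[(T3)] We have $x_s^{\Theta(M)}\circ x_t^M=0$ for $s=t$ and for $s=1-t$.
\end{description}
\end{Par}

\begin{Pro}\label{ProAT}
The functor $\Theta$ restricts to an autoequivalence of $\cA(k)$.
\end{Pro}
\begin{proof}
Let $A=M(L)\{n\}$ with $L/k$ finite, and put $W=\Theta(A)$. We show that $W$ is projective.

Let $h:W\to N[1]$ be a morphism with $N\in\cC$. By Lemma \ref{LemC}(1), $h\circ x_t^A=0$ for all $t$. So every $x_t^A$ factors through the fibre of $h$. By (T2), the morphism from this fibre to $W$ has a section, and therefore $h=0$.

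Next, descend $W$ to an object $W_0$ over a small subfield $k_0$. View $x_t^A$ as an element of $\Hom_L(\un,W_L\{-n\})$. By \ref{ParCont}, it is the value of some morphism
\begin{center}
$u:M(B)\{n\}\to W_0$
\end{center}
at an $L$-point of a smooth affine $k_0$-scheme $B$ of finite type. In particular, $x_t^A$ factors through $u_k:M(B_k)\{n\}\to W$. By \ref{ParCoh}(1), there are only countably many pairs $(B,u)$ up to isomorphism. Since $k'$ is uncountable, a single pair serves for uncountably many $t$. By (T2), $W$ is a retract of $M(B_k)\{n\}$.

Thus $W$ is projective, and $W\in\cA(k)$ by Theorem \ref{ThmProj}. Passing to sums and retracts gives $\Theta(\cA(k))\subset\cA(k)$.

Finally, apply this to the equivalence $M\mapsto\Phi(M^\vee)^\vee$. Its transported twist is isomorphic to $M\mapsto\Theta^{-1}(M^\vee)^\vee$. Since $\cA(k)$ is stable under duality, we get $\Theta^{-1}(\cA(k))\subset\cA(k)$.
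\end{proof}

\begin{Pro}\label{ProDegree}
The autoequivalence $\Theta$ of $\cA(k)$ has degree one.
\end{Pro}
\begin{proof}
By Lemma \ref{LemDetect}(2) and duality, there is a non-zero morphism from $\Phi(\un)$ to a Tate object. Tensoring $\Phi$ with a Tate object does not change $\Theta$ up to isomorphism. So we may assume that $\Hom_{k'}(\Phi(\un),\un)\neq0$.

Let $a$ be the degree of $\Theta$, and let $a'$ be the degree of $\Theta'=\Theta_{\Phi^{-1}}$ on $\cA(k')$. The group $\Hom_k(\un,\Theta(\un))$ is uncountable by (T1), so \eqref{EqHom} gives $a\geq1$. Likewise $a'\geq1$.

Let $P\subset\ZZ^2$ be the set of pairs $(m,n)$ such that $\Hom_{k'}(\Phi(A),B)\neq0$ for some $A\in\cA_m(k)$ and $B\in\cA_n(k')$. It contains $(0,0)$. We have
\begin{center}
$\Phi(A)\{1\}\simeq\Phi(\Theta A)$ \quad and \quad $\Theta'(\Phi A)\simeq\Phi(A\{1\})$.
\end{center}
Hence $P$ is stable under translation by $\pm(a,1)$ and by $\pm(1,a')$. It therefore contains $(r(aa'-1),0)$ for every $r\in\ZZ$.

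Now suppose that $(m,0)\in P$. There are $A\in\cA_m(k)$, a finite extension $L'/k'$ and a non-zero morphism $\Phi(A)\to M(L')$. By duality, the cycle module of $\Phi(A)^\vee$ has a non-zero element of degree $0$ over $L'$. Lemma \ref{LemDetect}(1) gives a non-zero morphism $\Phi(A)\to\TT$. So $A$ maps non-trivially to the fixed object $N=\Phi^{-1}(\TT)$, and $\hat N_{-m}(L)\neq0$ for some finite extension $L/k$. By \ref{ParCoh}(2), this bounds $m$ from above.

It follows that $aa'=1$, and so $a=1$.
\end{proof}

\subsection{First embedding}

\begin{Pro}\label{ProFirst}
There are a field embedding $\tau:k'\to k$ and an isomorphism $\Theta(\un)\simeq\TT$ which identifies $x_t^\un$ with $[\tau(t)]$ for all $t\in k'^\times$.
\end{Pro}
\begin{proof}
Apply Proposition \ref{ProLevels} to $\Theta$ and to $\Theta^2$. With Proposition \ref{ProDegree}, this gives $\Theta(\un)\simeq\chi_1\{1\}$ and $\Theta^2(\un)\simeq\chi_2\{2\}$, where $\chi_1$ and $\chi_2$ have dimension one. Choose bases of $\chi_1$ and $\chi_2$. By \eqref{EqHom}, the morphisms $x_t^{\un}$ and $x_t^{\Theta(\un)}$ are given by homomorphisms
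\begin{center}
$\varphi_0,\varphi_1:k'^\times\to\kb^\times_\QQ$.
\end{center}
They have countable kernels by (T1), and $G_k$ acts on the image of $\varphi_0$ through the character $\chi_1$, whose values are $\pm1$. By (T3), in $K_2^M(\kb)_\QQ$ we have
\begin{equation}\label{EqRel}
\{\varphi_0(t),\varphi_1(t)\}=0,\qquad\{\varphi_0(t),\varphi_1(1-t)\}=0.
\end{equation}

\emph{Construction of $\tau$.} Put $\delta_i=\dlog\circ\,\varphi_i$. These homomorphisms are sparse by Example \ref{ExeSparse}. The first relation in \eqref{EqRel} and Lemma \ref{LemProp} give $\delta_1=c\,\delta_0$ with $c\in\kb^\times$. The second relation then gives $\delta_0(t)\wedge\delta_0(1-t)=0$.

By Proposition \ref{ProSteinberg}, there is an embedding $\tau:k'\to\kb$ satisfying \eqref{EqTau} for $\delta_0$. The group $G_k$ acts on $\delta_0(t)$ and on $\delta_0(1-t)$ through the same character, so their ratio lies in $k$. Hence $\tau(t)\in k$ for almost all $t$, and so for all $t$.

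\emph{Comparison of differentials.} The forms $\delta_0(t)$ are closed. Differentiating \eqref{EqTau} gives $\dlog\tau(t)\wedge\delta_0(t)=0$ for almost all $t$. The homomorphism $\dlog\circ\,\tau$ is sparse, so Lemma \ref{LemProp} gives
\begin{center}
$\delta_i(t)=\lambda_i\,\dlog\tau(t)$ \quad for $i=0,1$ and all $t$,
\end{center}
with $\lambda_i\in\kb^\times$. Differentiating again gives $d\lambda_i\wedge\dlog\tau(t)=0$ for all $t$. Therefore $d\lambda_i=0$ and $\lambda_i\in\Qb$.

Choose $t$ such that $z=\tau(t)$ is transcendental, and write $\varphi_i(t)=\frac1q[u]$ with $u\in\kb^\times$ and $q\geq1$. Then $\dlog u=q\lambda_i\dlog z$, so $\Qb(z,u)$ is the function field of a curve over $\Qb$. Comparing residues at a zero of $z$ shows that $\lambda_i\in\QQ$.

After rescaling the bases of $\chi_1$ and $\chi_2$, we may assume that $\lambda_0=\lambda_1=1$. The forms $\delta_0(t)=\dlog\tau(t)$ are $G_k$-invariant and not all zero. So $\chi_1$ is trivial, and $\Theta(\un)\simeq\TT$.

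\emph{Removal of constants.} We now have $\varphi_i(t)=[\tau(t)]+\varepsilon_i(t)$, where $\varepsilon_i$ is a homomorphism to $\Qb^\times_\QQ$. Let $z=\tau(t)$ be transcendental. By Lemma \ref{LemInj}, the relation
\begin{center}
$\bigl\{[z]+\varepsilon_0(t),\,[1-z]+\varepsilon_1(1-t)\bigr\}=0$
\end{center}
holds in $K_2^M(\Qb(z))_\QQ$. Its residue at $z=1$ is $\pm\varepsilon_0(t)$. Thus $\varepsilon_0$ vanishes on almost all elements, hence identically.
\end{proof}

\subsection{Second embedding}

Proposition \ref{ProFirst}, applied to $\Phi^{-1}$, gives an embedding $\rho:k\to k'$. We compare it with $\tau$ by means of the following notion.

\begin{Def}
Let $F$ be an uncountable field with embeddings $\alpha:F\to k$ and $\beta:F\to k'$. An object $M\in\cD(k)$ is \emph{$(\alpha,\beta)$-compatible} (for $\Phi$) if there is an isomorphism $\iota_M:\Phi(M\{1\})\to\Phi(M)\{1\}$ such that
\begin{center}
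$\iota_M\circ\Phi([\alpha(t)]_M)=[\beta(t)]_{\Phi(M)}$ \quad for all $t\in F^\times$.
\end{center}
This property persists when $\alpha$ and $\beta$ are precomposed with the same embedding of an uncountable field.
\end{Def}

\begin{Lem}\label{LemCompare}
Let $M$ be $(\alpha_1,\beta)$-compatible and let $N$ be $(\alpha_2,\beta)$-compatible. If $\Hom_k(M,N)\neq0$, then $\alpha_1=\alpha_2$.
\end{Lem}
\begin{proof}
Let $f:M\to N$ be non-zero. Define $f':M\to N$ by
\begin{center}
$\Phi(f'\{1\})=\iota_N^{-1}\circ\Phi(f)\{1\}\circ\iota_M$.
\end{center}
By naturality over $k'$, we have $[\beta(t)]_{\Phi(N)}\circ\Phi(f)=\Phi(f)\{1\}\circ[\beta(t)]_{\Phi(M)}$. Over $k$ this becomes $[\alpha_2(t)]\cdot f=[\alpha_1(t)]\cdot f'$. We conclude by Lemma \ref{LemRigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $A$ be a Tate object over $k$. Proposition \ref{ProFirst}, applied to the equivalence $\Phi(A\otimes-)$, gives an embedding $\tau_A:k'\to k$ such that $A$ is $(\tau_A,\Id)$-compatible. By Lemmas \ref{LemCompare} and \ref{LemDetect}(3), we have $\tau_A=\tau$ for every $A$. In particular, every Tate object is $(\tau\rho,\rho)$-compatible.

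On the other hand, by the definition of $\rho$, the object $M=\Phi^{-1}(\un)$ is $(\Id,\rho)$-compatible. It receives a non-zero morphism from a Tate object by Lemma \ref{LemDetect}(2). So Lemma \ref{LemCompare} gives $\tau\rho=\Id_k$. Thus $\tau$ is surjective, and $\sigma_\Phi=\rho=\tau^{-1}$ is an isomorphism with the required property.

Uniqueness follows from Lemma \ref{LemCompare} with both objects equal to $\un$. The claim about base change follows from uniqueness.

Now let $\Psi$ be a second equivalence. The object $M$ is $(\Id,\sigma_\Phi)$-compatible for $\Phi$, and $\Phi(M)\simeq\un$ is $(\Id,\sigma_\Psi)$-compatible for $\Psi$. So $M$ is $((\sigma_\Psi\sigma_\Phi)^{-1},\Id)$-compatible for $\Psi\Phi$. Every Tate object is $(\sigma_{\Psi\Phi}^{-1},\Id)$-compatible for $\Psi\Phi$, and one of them maps non-trivially to $M$. Lemma \ref{LemCompare} gives $\sigma_{\Psi\Phi}=\sigma_\Psi\sigma_\Phi$.
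\end{proof}

\section{Applications}\label{SecApp}

\subsection{The stable homotopy category}

\begin{Par}\label{ParMorel}
Let $F$ be a field. Morel's decomposition writes $\SH(F)_\QQ$ as a product $\SH(F)_\QQ^+\times\SH(F)_\QQ^-$. The first factor is equivalent to $\DM(F,\QQ)$ by \cite[Theorems 16.1.4 and 16.2.13]{CD19}. By \cite{Bac18}, the second is equivalent to the derived category of sheaves of $\QQ$-vector spaces on the profinite space of orderings of $F$.

The category of compact objects of $\SH(F)_\QQ$ is therefore $\cD(F)\times\cR(F)$. Here $\cR(F)$ is the category of perfect complexes over the ring of locally constant $\QQ$-valued functions on the space of orderings. This ring is a filtered union of finite products of copies of $\QQ$. So every morphism $f$ of $\cR(F)$ is defined over a semisimple ring, and satisfies $f=fgf$ for some $g$.
\end{Par}

\begin{The}\label{ThmSH}
Let $\mathcal{T}(F)$ be one of $\SH(F)$, $\DM(F,\ZZ)$ and $\DM(F,\QQ)$, or the subcategory of compact objects of one of them. Let $k$ and $k'$ be fields of characteristic zero, with $k$ uncountable. Every equivalence of categories $\Phi:\mathcal{T}(k)\to\mathcal{T}(k')$ determines a field isomorphism $\sigma_\Phi:k\to k'$.

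This isomorphism depends only on the isomorphism class of $\Phi$, is compatible with composition, and equals $\sigma$ when $\Phi$ is the base change along an isomorphism $\sigma$.
\end{The}
\begin{proof}
An equivalence preserves coproducts, hence compact objects. Restrict $\Phi$ to compact objects, tensor the groups of morphisms with $\QQ$, and take idempotent completions.

For motives, this gives an equivalence $\cD(k)\simeq\cD(k')$. The group $\Hom_k(\un,\TT)$ is uncountable, so $k'$ is uncountable by \ref{ParCoh}(1). Theorem \ref{ThmMain} then applies.

For $\SH$, we obtain an equivalence
\begin{center}
$\Phi:\cD(k)\times\cR(k)\to\cD(k')\times\cR(k')$.
\end{center}
It suffices to show that it matches the first factors.

A Tate object of $\cD(k)$ has endomorphism ring $\QQ$, so its image lies in one of the two factors. By Lemma \ref{LemDetect}(3), all Tate objects are sent to the same factor. That factor is not $\cR(k')$, since $\Hom_k(\un,\TT)\neq0$ and $\Hom_k(\TT,\un)=0$, which is incompatible with \ref{ParMorel}.

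Now let $N\in\cD(k)$. The component of $\Phi(N)$ in $\cR(k')$ corresponds to a retract of $N$ which receives no non-zero morphism from a Tate object. This retract is zero by Lemma \ref{LemDetect}(2). Hence $\Phi(\cD(k))\subset\cD(k')$. As before, $k'$ is then uncountable, and the same argument applies to $\Phi^{-1}$.
\end{proof}

\subsection{Autoequivalences}

\begin{Cor}
Let $k$ be an uncountable field of characteristic zero. Let $\Gamma$ be the group of isomorphism classes of autoequivalences of the category of compact objects of $\SH(k)$. The base change homomorphism $\Aut(k)\to\Gamma$ is injective and has a canonical retraction. In particular, $\Gamma$ is a semidirect product of $\Aut(k)$ and a normal subgroup.
\end{Cor}
\begin{proof}
The retraction is $\Phi\mapsto\sigma_\Phi$.
\end{proof}

\subsection{Local fields and birational geometry}

Theorem \ref{ThmSH} separates fields which Galois theory does not. For example, non-isomorphic finite extensions of $\QQ_p$ have inequivalent stable homotopy categories, even when their absolute Galois groups are isomorphic. The same holds for non-isomorphic uncountable real closed fields, although they have the same Galois group and the same Grothendieck-Witt ring.

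For function fields we obtain the following.

\begin{The}\label{ThmBir}
Let $K$ be $\CC$, $\RR$ or $\QQ_p$, and let $X$ and $Y$ be geometrically integral $K$-varieties. The categories $\SH(K(X))$ and $\SH(K(Y))$ are equivalent if and only if $Y$ is birational over $K$ to a conjugate of $X$ by an automorphism of $K$. For $K=\RR$ or $\QQ_p$, this means that $X$ and $Y$ are birational over $K$.
\end{The}
\begin{proof}
By Theorem \ref{ThmSH}, the categories are equivalent if and only if the abstract fields $K(X)$ and $K(Y)$ are isomorphic. It remains to see that such an isomorphism preserves $K$.

Fix an odd prime $\ell$, different from $p$ in the $p$-adic case. A non-zero element of $K(X)$ which is an $\ell^n$-th power for every $n$ has value zero at all divisorial valuations over $K$. It is therefore algebraic over $K$, and it lies in $K$ because $X$ is geometrically integral. Conversely, such elements generate the field $K$, since the groups $\CC^\times$, $\RR^\times$ and $1+p\ZZ_p$ are $\ell$-divisible. So $K$ is determined by the abstract field $K(X)$.

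The last claim holds because $\RR$ and $\QQ_p$ have no non-trivial automorphisms.
\end{proof}

\begin{thebibliography}{MVW06}

\bibitem[Bac17]{Bac17} T.~Bachmann. On the invertibility of motives of affine quadrics. \emph{Doc. Math.} 22 (2017).

\bibitem[Bac18]{Bac18} T.~Bachmann. Motivic and real \'etale stable homotopy theory. \emph{Compos. Math.} 154 (2018).

\bibitem[Bal05]{Bal05} P.~Balmer. The spectrum of prime ideals in tensor triangulated categories. \emph{J. Reine Angew. Math.} 588 (2005).

\bibitem[BO01]{BO01} A.~Bondal and D.~Orlov. Reconstruction of a variety from the derived category and groups of autoequivalences. \emph{Compos. Math.} 125 (2001).

\bibitem[Bon10]{Bon10} M.~Bondarko. Motivically functorial coniveau spectral sequences; direct summands of cohomology of function fields. \emph{Doc. Math.}, extra volume for A.~Suslin (2010).

\bibitem[Bor74]{Bor74} A.~Borel. Stable real cohomology of arithmetic groups. \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974).

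\bibitem[BRT19]{BRT19} F.~Bogomolov, M.~Rovinsky and Yu.~Tschinkel. Homomorphisms of multiplicative groups of fields preserving algebraic dependence. \emph{Eur. J. Math.} 5 (2019).

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas. Remarks on correspondences and algebraic cycles. \emph{Amer. J. Math.} 105 (1983).

\bibitem[BT09]{BT09} F.~Bogomolov and Yu.~Tschinkel. Milnor $K_2$ and field homomorphisms. In \emph{Surveys in Differential Geometry XIII}, International Press, 2009.

\bibitem[CD19]{CD19} D.-C.~Cisinski and F.~D\'eglise. \emph{Triangulated categories of mixed motives}. Springer Monographs in Mathematics, 2019.

\bibitem[CP21]{CP21} A.~Cadoret and A.~Pirutka. Reconstructing function fields from Milnor K-theory. \emph{Algebra Number Theory} 15 (2021).

\bibitem[D\'eg11]{Deg11} F.~D\'eglise. Modules homotopiques. \emph{Amer. J. Math.} 133 (2011).

\bibitem[Fel21]{Fel21} N.~Feld. Morel homotopy modules and Milnor-Witt cycle modules. \emph{Doc. Math.} 26 (2021).

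\bibitem[JR79]{JR79} M.~Jarden and J.~Ritter. On the characterization of local fields by their absolute Galois groups. \emph{J. Number Theory} 11 (1979).

\bibitem[Mor04]{Mor04} F.~Morel. On the motivic $\pi_0$ of the sphere spectrum. In \emph{Axiomatic, enriched and motivic homotopy theory}, Kluwer, 2004.

\bibitem[MVW06]{MVW06} C.~Mazza, V.~Voevodsky and C.~Weibel. \emph{Lecture notes on motivic cohomology}. Clay Mathematics Monographs 2, 2006.

\bibitem[R{\O}08]{RO08} O.~R\"ondigs and P.~A.~{\O}stv{\ae}r. Rigidity in motivic homotopy theory. \emph{Math. Ann.} 341 (2008).

\bibitem[Ros96]{Ros96} M.~Rost. Chow groups with coefficients. \emph{Doc. Math.} 1 (1996).

\bibitem[Top22]{Top22} A.~Topaz. Algebraic dependence and Milnor K-theory. Preprint, 2022.

\bibitem[Tot16]{Tot16} B.~Totaro. The motive of a classifying space. \emph{Geom. Topol.} 20 (2016).

\bibitem[Voe00]{Voe00} V.~Voevodsky. Triangulated categories of motives over a field. In \emph{Cycles, transfers, and motivic homology theories}, Ann. of Math. Stud. 143, 2000.

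\end{thebibliography}

\end{document}
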